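\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm,letterpaper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\title[The Fundamental Gap in Nonnegative Curvature]{The Fundamental Gap in Nonnegative Curvature:\\ A Universal Bound Exists Exactly in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dirichlet eigenvalues of every compact surface with nonnegative curvature, convex boundary and diameter $D$ satisfy $\lambda_2-\lambda_1\ge c/D^2$ with an absolute constant $c>0$, and we determine the gap up to an absolute factor. In every dimension $n\geq3$ no such bound exists. The gap can be exponentially small in the ratio of diameter to inradius, and this rate is optimal. Convex domains with arbitrarily small normalized gap occur for positively curved metrics on $\CP^m$, $m\ge2$, that are arbitrarily $C^0$-close to the Fubini--Study metric.
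\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a compact connected Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary, for instance the closure of a bounded smooth domain. Let $u_1>0$ and $u_2$ be $L^2$-orthonormal eigenfunctions for the two lowest Dirichlet eigenvalues:
\begin{align*}
\Delta u_i&=-\lambda_iu_i&&\text{in }\Omega,\\
u_i&=0&&\text{on }\partial\Omega.
\end{align*}
The \emph{fundamental gap} is $\Gamma=\lambda_2-\lambda_1$. All distances are measured inside $\Omega$. We write $D$ for the diameter, $\rho$ for the distance to $\partial\Omega$, and $R=\max\rho$ for the inradius. The boundary is \emph{convex} if its second fundamental form is nonnegative.

For convex domains in $\R^n$, Brascamp and Lieb~\cite{BL} showed that $u_1$ is log-concave. Singer, Wong, Yau, and Yau~\cite{SWYY} deduced that $\Gamma\ge\pi^2/(4D^2)$, and Andrews and Clutterbuck~\cite{AC} obtained the sharp bound $3\pi^2/D^2$. The same program was carried out on the sphere in~\cite{LW,SWW,HW,DSW21}. In the other direction, $D^2\Gamma$ can be arbitrarily small for convex domains in hyperbolic space~\cite{BCN}. Khan and Nguyen~\cite{KN} showed that a single plane of negative sectional curvature is enough for this to happen.

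In variable positive curvature, work has centered on extending log-concavity. Khan, Nguyen, Tuerkoen, and Wei~\cite{KNTW} proved log-concavity and a gap estimate on surfaces whose curvature $K>0$ satisfies a lower bound on $\Delta\log K$; see also~\cite{KTW}. Lu's conjecture on log-concavity in complex projective space~\cite{DSW19} was studied by Xia~\cite{Xia} and Cho~\cite{Cho} under stronger convexity assumptions, and by Hsu~\cite{Hsu} under symmetry. The gap estimate of Oden, Sung, and Wang~\cite{OSW} applies to general manifolds, but it depends on an interior rolling ball condition.

Behind these results lies the question of whether nonnegative sectional curvature and convexity alone bound the gap from below in terms of the diameter. We answer it in every dimension.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}[\upshape(i)]
\item There is an absolute constant $c>0$ such that every compact connected surface with nonnegative curvature and nonempty convex boundary satisfies $\Gamma\ge c/D^2$.
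\item For every $n\ge3$ and $\varepsilon>0$, the closed $n$-ball carries a metric with positive sectional curvature and strictly convex boundary for which $\Gamma<\varepsilon/D^2$.
\end{enumerate}
\end{theorem}

Part (i) requires no upper curvature bound and no control of curvature derivatives, and its proof does not use log-concavity. To our knowledge, part (ii) gives the first examples in nonnegative curvature with arbitrarily small $D^2\Gamma$.

Both parts follow from more precise statements. Call $\Omega$ \emph{admissible} if it has nonnegative sectional curvature and convex boundary. On an admissible surface, the gap can be read off from $\rho$.

\begin{theorem}\label{thm:surface}
Let $\Omega$ be an admissible surface. Choose a point $o$ with $\rho(o)=R$, and define $L>0$ by
\begin{equation}\label{eq:L}
\frac1{L^2}=\min_{x\ne o}\left\{\frac1{d(o,x)^2}+\frac{R-\rho(x)}{R^3}\right\}.
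\end{equation}
Then $cL^{-2}\le\Gamma\le CL^{-2}$, where $c,C>0$ are absolute constants.
\end{theorem}

The length $L$ is an intrinsic version of the scale introduced by Jerison~\cite{Jer} for convex planar domains and studied further by Grieser and Jerison~\cite{GJ}. In higher dimensions, the worst possible gap is exponentially small in $D/R$.

\begin{theorem}\label{thm:exp}\leavevmode
\begin{enumerate}[\upshape(i)]
\item Every admissible $n$-manifold satisfies $D^2\Gamma\ge e^{-C_nD/R}$, where $C_n$ depends only on $n$.
\item For every $n\ge3$ there are $c_n>0$ and a family of caps, each cut by a hyperplane from a smooth convex hypersurface in $\R^{n+1}$, along which $D/R\to\infty$ and $D^2\Gamma\le e^{-c_nD/R}$. These caps have positive sectional curvature and strictly convex boundary. On each of them the set $\{u_1>e^{-c_nD/R}\max u_1\}$ is disconnected.
\end{enumerate}
\end{theorem}

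These examples can be placed inside any positively curved manifold.

\begin{theorem}\label{thm:perturb}
Let $(M,g)$ have dimension $n\ge3$ and $\sec_g>\kappa\ge0$. Given $p\in M$ and $\varepsilon>0$, there is a smooth metric $\tilde g$, equal to $g$ outside $B(p,\varepsilon)$, such that
\[
g\le\tilde g\le(1+\varepsilon)g,\qquad \sec_{\tilde g}>\kappa,
\]
and $B(p,\varepsilon)$ contains a $\tilde g$-geodesically convex domain with smooth strictly convex boundary and $D^2\Gamma<\varepsilon$.
\end{theorem}

In particular, a gap estimate for all convex domains in $\CP^m$, $m\ge2$, cannot rest only on a lower curvature bound and the bi-Lipschitz geometry of the metric. Applying the theorem at a divergent sequence of points of a paraboloid also gives a single complete positively curved metric on $\R^n$, $n\ge3$, whose convex domains have $\inf D^2\Gamma=0$. We make no claim about the Fubini--Study metric itself. We also do not determine the best constant in Theorem~\ref{thm:main}(i), which is at most $\pi^2$ (Remark~\ref{rem:constant}).

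The paper is organized as follows. In Section~\ref{sec:general}, we integrate along the normals to the boundary. This exhibits $\sin(\pi\rho/2R)$ as a supersolution in every dimension and leads to Theorem~\ref{thm:exp}(i).

In Section~\ref{sec:surfaces}, we use the fact that a geodesic in a surface is a totally geodesic hypersurface, so that a cosine of the distance to it is a subsolution. Along geodesics where $\rho$ is nearly maximal, the eigenvalues of the subsolution and the supersolution differ by $O(L^{-2})$. This gives a Harnack inequality for $u_1$ over distances of order $L$, which takes the place of log-concavity.

In Section~\ref{sec:higher}, we show that the first eigenvalue of a convex cap of dimension at least two can decrease when the cap is pushed inward. A thin convex hypersurface with such caps as cross-sections behaves like a Schr\"odinger operator with a double-well potential.

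\section*{AI Disclosure}
The arguments and the text of this paper were produced by Claude, an AI system made by Anthropic.

\section{The Boundary Distance and the Exponential Lower Bound}\label{sec:general}

In this section and the next, $\Omega$ is admissible and is rescaled so that $R=1$. A \emph{segment} is a shortest path parametrized by arc length. We write $|E|$ for the volume of a set $E$, and $F_E$ for the mean of a function $F$ over $E$.

We first recall some standard facts. The space $\Omega$ is an Alexandrov space of nonnegative curvature, and $\rho$ is concave along segments~\cite[Theorem~1.10]{CG}. Hence a segment with endpoints in $\{\rho\ge a\}$, $a>0$, stays in this set and is a Riemannian geodesic. Suppose that $E\subset E'$ are subsets of the interior and that all segments with endpoints in $E$ lie in $E'$. The segment inequality of Cheeger and Colding~\cite[Theorem~2.11]{CC}, whose proof uses only volume comparison along these segments, then gives
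\begin{equation}\label{eq:poincare}
\int_E|F-F_E|^2\le C_n(\diam E)^2\int_{E'}|\nabla F|^2
\end{equation}
for locally Lipschitz $F$. We also have
\begin{equation}\label{eq:CY}
\lambda_2\le C_n,\qquad |\nabla\log u_1|\le C_n/\rho.
\end{equation}
The first bound follows from Cheng's eigenvalue comparison~\cite{Cheng} on two disjoint interior balls of radius $1/4$. The second is the Cheng--Yau estimate~\cite{CY} for the positive harmonic function $e^{\sqrt{\lambda_1}\,t}u_1$ on $\Omega\times\R$. Finally, integration by parts gives
\begin{equation}\label{eq:ground}
\int u_1^2\,|\nabla(f/u_1)|^2=\int\bigl(|\nabla f|^2-\lambda_1f^2\bigr),\qquad f\in H^1_0(\Omega).
\end{equation}

For $y\in\partial\Omega$, let $\tau(y)\le1$ be the last time at which the inward normal geodesic from $y$ realizes the distance to $\partial\Omega$. Up to a null set, $\Omega$ is parametrized by $\{(y,t):0<t<\tau(y)\}$. In these coordinates $\rho=t$, and the volume element is $J(y,t)\,dt\,dy$ with $J(y,0)=1$ and $\partial_tJ\le0$. We regard $\tau$ as a function on $\Omega$ that is constant along these normals, and set
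\[
h=\sin\frac{\pi\rho}2,\qquad Q(f)=\int\Bigl(|\nabla f|^2-\frac{\pi^2}4f^2\Bigr).
\]
The next lemma includes two remainder terms for the bound $\lambda_1\ge\pi^2/4$ of Li--Yau~\cite{LY} and Kasue~\cite{Kas}.

\begin{lemma}[Inequalities along the normals]\label{lem:normal}
Every smooth function $f$ on $\Omega$ that vanishes on $\partial\Omega$ satisfies
\begin{align}
\int\rho^{-2}f^2&\le4\int|\nabla f|^2,\label{eq:hardy}\\
\frac{\pi^2}4\int(\tau^{-2}-1)f^2&\le Q(f),\label{eq:potential}\\
\int h^2|\nabla(f/h)|^2&\le Q(f).\label{eq:super}
\end{align}
\end{lemma}

\begin{proof}
Let $0<\sigma\le\tau\le1$. For a smooth function $f(t)$ with $f(0)=0$, we have the classical inequalities
\[
\int_0^\sigma t^{-2}f^2\le4\int_0^\sigma f'^2,\qquad \frac{\pi^2}{4\tau^2}\int_0^\sigma f^2\le\int_0^\sigma f'^2.
\]
With $h=\sin(\pi t/2)$, we also have
\[
\int_0^\sigma\Bigl(f'^2-\frac{\pi^2}4f^2\Bigr)-\int_0^\sigma h^2\bigl((f/h)'\bigr)^2=\frac{h'(\sigma)}{h(\sigma)}f(\sigma)^2\ge0.
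\]
Since $J(y,\cdot)$ is nonincreasing, it is a positive superposition of indicator functions of intervals $(0,\sigma)$ with $\sigma\le\tau(y)$. So the three inequalities hold on $(0,\tau(y))$ with the weight $J(y,\cdot)$. Now integrate in $y$. For \eqref{eq:super}, note also that $\nabla f$ and $h\nabla(f/h)$ have the same component orthogonal to $\nabla\rho$.
\end{proof}

Let $\cS$ be the set of $f\in\operatorname{span}\{u_1,u_2\}$ with $\int f^2=1$. Every $f\in\cS$ has $\int|\nabla f|^2\le\lambda_2$. By \eqref{eq:CY}, \eqref{eq:ground} and \eqref{eq:hardy}, there is a constant $a=a_n\in(0,1/2]$ such that
\begin{equation}\label{eq:S}
\int_{\{\rho<a\}}f^2\le\frac14,\qquad \int u_1^2\,|\nabla(f/u_1)|^2\le\Gamma\qquad\text{for all }f\in\cS.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exp}(i)]
The set $W=\{\rho\ge a\}$ contains all segments between its points, so \eqref{eq:CY} gives $\max_Wu_1\le e^{C_nD/a}\min_Wu_1$. Choose $f\in\cS$ such that $w=f/u_1$ has mean zero on $W$. By \eqref{eq:S} and \eqref{eq:poincare},
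\[
\frac34\le\int_Wu_1^2w^2\le C_nD^2\Bigl(\max_Wu_1^2\Bigr)\int_W|\nabla w|^2\le C_ne^{2C_nD/a}D^2\Gamma.
\]
Since $D\ge1$, the claim follows after enlarging $C_n$.
\end{proof}

\section{The Gap on Surfaces}\label{sec:surfaces}

Now let $n=2$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. In Section~\ref{sub:thin}, we reduce to large $L$ and show that $\Omega$ then behaves like an interval at scales larger than one. In Section~\ref{sub:sub}, we construct the subsolution and locate the first two eigenfunctions. In Section~\ref{sub:harnack}, we prove the Harnack inequality and Theorem~\ref{thm:surface}.

\subsection{Reduction to Thin Surfaces}\label{sub:thin}

A minimizer $x_0$ in \eqref{eq:L} satisfies $d(o,x_0)\ge L$ and $\rho(x_0)\ge1-L^{-2}$. By concavity of $\rho$, there is a segment
\begin{equation}\label{eq:gamma0}
\gamma_0:[0,L]\to\{\rho\ge1-L^{-2}\}.
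\end{equation}
On the other hand, \eqref{eq:L} gives $1-\rho\ge\frac34L^{-2}$ at all points at distance $2L$ from $o$. The function $1-\rho$ is convex and vanishes at $o$, so
\begin{equation}\label{eq:growth}
1-\rho(x)\ge\frac{3\,d(o,x)}{8L^3}\qquad\text{whenever }d(o,x)\ge2L.
\end{equation}
In particular $D\le\max\{4L,6L^3\}$. Testing \eqref{eq:L} with a boundary point nearest to $o$ gives $L^2\ge1/2$. Therefore, for any fixed $L_0$, Theorem~\ref{thm:exp}(i) and \eqref{eq:CY} prove Theorem~\ref{thm:surface} in the range $L\le L_0$.

From now on we assume that $L\ge L_0$. Here $L_0\ge100$ is an absolute constant that will be increased finitely many times, and the other constants below do not depend on it. We fix $r_0=1/16$.

\begin{lemma}[Area bounds]\label{lem:area}
We have $|B(x,r)|\le9\pi r$ for all $x\in\Omega$ and $r\ge1$. If $\rho(x)\ge3/4$, then $|B(x,r_0)|\ge c$.
\end{lemma}

\begin{proof}
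Attach a flat half-cylinder to each component of $\partial\Omega$. By the gluing theorem~\cite[Theorem~2.1]{Pet}, the result is an Alexandrov surface of nonnegative curvature. Its balls of radius $3r$ therefore have area at most $9\pi r^2$~\cite[\S10]{BGP}. Let $\Sigma=\partial\Omega\cap B(x,2r)$. The set $\Sigma\times[0,r]$ lies within distance $3r$ of $x$, so $\Sigma$ has length at most $9\pi r$. Every point of $B(x,r)$ lies on a normal of length at most $1$ starting from $\Sigma$, and $J\le1$. This proves the first bound.

Suppose the second bound fails. Then there are admissible surfaces $\Omega_j$ with $R=1$ and $L\ge100$, and points $x_j$ with $\rho_j(x_j)\ge3/4$ and $|B(x_j,r_0)|\to0$. One endpoint of the segment \eqref{eq:gamma0} is at distance at least $L/2$ from $x_j$. Hence some segment $\gamma_j:[0,6]\to\{\rho_j\ge3/4\}$ starts at $x_j$. Choose $z_j\in\partial\Omega_j$ with $d(z_j,\gamma_j(3))\le1$.

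After passing to a subsequence, $(\Omega_j,x_j)$ converges in the pointed Gromov--Hausdorff sense to an Alexandrov space $X$, with $\gamma_j\to\gamma$ and $z_j\to z$. Area is continuous under convergence without collapse~\cite[\S10]{BGP}, so $X$ has dimension one. It is therefore a one-dimensional manifold, possibly with boundary, and the closed unit ball about $\gamma(3)$ is contained in $\gamma$. But $z$ lies in this ball and has distance at least $3/4$ from $\gamma$, a contradiction.
\end{proof}

For $\rho(x)\ge3/4$, write $\overline F(x)$ for the mean of $F$ over $B(x,r_0)$. For a segment $\gamma$ in $\{\rho\ge3/4\}$, let $N(\gamma)$ be its open $\frac14$-neighborhood. On $N(\gamma)$ we have $\rho\ge1/2$ and $h\ge1/2$.

\begin{lemma}[Oscillation along a segment]\label{lem:chain}
Let $\gamma$ be a segment in $\{\rho\ge3/4\}$ from $x$ to $y$, and let $F$ be locally Lipschitz on $N(\gamma)$. Then
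\[
|\overline F(x)-\overline F(y)|^2\le C\bigl(1+d(x,y)\bigr)\int_{N(\gamma)}|\nabla F|^2.
\]
\end{lemma}

\begin{proof}
Divide $\gamma$ into $\lceil d(x,y)/r_0\rceil$ equal pieces with endpoints $y_0,y_1,\ldots$. The ball $E=B(y_i,2r_0)$ contains $B(y_i,r_0)$ and $B(y_{i+1},r_0)$, and segments between its points lie in $B(y_i,1/4)$. By \eqref{eq:poincare} and Lemma~\ref{lem:area},
\[
|\overline F(y_i)-\overline F(y_{i+1})|^2\le C\int_E|F-F_E|^2\le C\int_{B(y_i,1/4)}|\nabla F|^2.
\]
The balls $B(y_i,1/4)$ have bounded overlap because $\gamma$ is minimizing. Summing and applying the Cauchy--Schwarz inequality proves the lemma.
\end{proof}

\subsection{Subsolutions along Geodesics}\label{sub:sub}

The following counterpart of \eqref{eq:super} is the main place where the dimension is used.

\begin{lemma}[Geodesic subsolution]\label{lem:sub}
Let $0<\delta\le1/4$ and $\ell>2$, and let $\gamma:[0,\ell]\to\{\rho\ge1-\delta\}$ be a segment. Let $d_\gamma$ be the distance to $\gamma$, and let $\eta:\R\to[0,1]$ be Lipschitz with support in $[1,\ell-1]$. Set
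\[
k=\frac\pi{2(1-\delta)},\qquad \varphi=\cos\bigl(k\min\{d_\gamma,1-\delta\}\bigr),\qquad \chi=\eta\bigl(d(\gamma(0),\cdot)\bigr).
\]
Then $\chi\varphi\in H^1_0(\Omega)$, and
\begin{equation}\label{eq:sub}
Q(\chi\varphi)\le\int\varphi^2|\nabla\chi|^2+C\delta\int\chi^2\varphi^2\le C\ell\bigl(\|\eta'\|_\infty^2+\delta\bigr).
\end{equation}
Moreover, $\varphi\ge1/2$ on $N(\gamma)$.
\end{lemma}

\begin{proof}
The function $\varphi$ is Lipschitz and vanishes on $\partial\Omega$. It is at least $\cos(\pi/6)$ on $N(\gamma)$. Put $\psi=\chi^2\varphi\ge0$. A point where $\psi>0$ has distance less than $1-\delta$ from $\gamma$, and distance at least $1$ from both endpoints of $\gamma$. So a shortest path from it to $\gamma$ avoids $\partial\Omega$ and meets $\gamma$ orthogonally at an interior point.

Up to a null set, $\{\psi>0\}$ is therefore covered injectively by Fermi coordinates $(s,t)$ on the two sides of $\gamma$, with $0<s<\ell$ and $0<t<\sigma(s)$. Here $\sigma(s)$ is the last time in $[0,1-\delta]$ at which the normal geodesic from $\gamma(s)$ realizes the distance to $\gamma$. In these coordinates $\varphi=\cos kt$, and the area element is $j\,ds\,dt$ with $j>0$ and $j_{tt}=-Kj$. Since $\gamma$ is a geodesic, $j_t(s,0)=0$. Since $K\ge0$, it follows that $j_t\le0$. Also $\varphi_t\le0$ and $\varphi_t(s,0)=0$. Hence
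\[
\int_0^{\sigma}\varphi_t\psi_t\,j\,dt=\bigl[\varphi_t\psi j\bigr]_0^{\sigma}+\int_0^{\sigma}\bigl(k^2\varphi j-\varphi_tj_t\bigr)\psi\,dt\le k^2\int_0^{\sigma}\varphi\psi\,j\,dt.
\]
Integrating in $s$ on both sides of $\gamma$, we get $\int\langle\nabla\varphi,\nabla\psi\rangle\le k^2\int\chi^2\varphi^2$. The first inequality in \eqref{eq:sub} now follows from
\[
|\nabla(\chi\varphi)|^2=\langle\nabla\varphi,\nabla\psi\rangle+\varphi^2|\nabla\chi|^2,\qquad k^2\le\frac{\pi^2}4+C\delta.
\]
The second holds because $\{\varphi>0\}\subset B(\gamma(0),\ell+1)$, and this ball has area at most $C\ell$.
\end{proof}

\begin{proposition}[The first two eigenvalues]\label{prop:eigen}
We have $\pi^2/4\le\lambda_1<\lambda_2\le\pi^2/4+CL^{-2}$. In particular, $Q(f)\le CL^{-2}$ for every $f\in\cS$.
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{eq:super}. For the upper bound, apply Lemma~\ref{lem:sub} to the segment \eqref{eq:gamma0} with $\delta=L^{-2}$. Choose cutoffs $\eta_1,\eta_2$ with disjoint supports, each equal to $1$ on an interval of length $L/8$, with $|\eta_i'|\le C/L$. Then $Q(\chi_i\varphi)\le C/L$. The set $\{\chi_i=1\}$ contains at least $cL$ disjoint balls of radius $r_0$ centered on $\gamma_0$. Thus $\int\chi_i^2\varphi^2\ge cL$ by Lemma~\ref{lem:area}. The two test functions have disjoint supports, so the min--max principle gives the claim.
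\end{proof}

We can now show that the low eigenfunctions are large somewhere in the set where $\rho$ is nearly maximal, and that their local means vary slowly there.

\begin{lemma}[Localization]\label{lem:local}
There are absolute constants $A\ge1$, $c_0>0$ and $\theta\in(0,1)$ with the following property. Let $\cC=\{\rho\ge1-AL^{-2}\}$. For every $f\in\cS$, the function $F=f/h$ satisfies
\begin{gather}
\max_{\cC}|\overline F|\ge c_0L^{-1/2},\label{eq:large}\\
|\overline F(x)-\overline F(y)|\le\tfrac14c_0L^{-1/2}\qquad\text{for }x,y\in\cC\text{ with }d(x,y)\le2\theta L.\label{eq:slow}
\end{gather}
Moreover, $\diam\cC\le6AL$.
\end{lemma}

\begin{proof}
On the set $\{\tau<1-AL^{-2}\}$ we have $\tau^{-2}-1\ge AL^{-2}$. By \eqref{eq:potential} and Proposition~\ref{prop:eigen}, the integral of $f^2$ over this set is at most $C/A$. Fix $A\ge1$ with $C/A\le1/4$, and increase $L_0$ so that $AL^{-2}\le1/4$. A point with $\tau\ge1-AL^{-2}$ lies on a normal of length at most $1$ that ends in $\cC$. Together with \eqref{eq:S}, this gives
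\[
\int_Ef^2\ge\frac12,\qquad\text{where } E=\{\rho\ge a\}\cap\{d(\cdot,\cC)\le1\}.
\]

By \eqref{eq:growth}, $\cC\subset B(o,3AL)$, which gives the diameter bound. Let $\{x_i\}$ be a maximal $1$-separated subset of $\cC$. By Lemma~\ref{lem:area}, it has at most $CL$ points, and the balls $B(x_i,4)$ have bounded overlap. The sets $E_i=B(x_i,2)\cap\{\rho\ge a\}$ cover $E$, and $E_i$ contains $B(x_i,r_0)$. Segments between points of $E_i$ lie in $B(x_i,4)\cap\{\rho\ge a\}$, where $h\ge a$. Hence \eqref{eq:poincare} and Lemma~\ref{lem:area} give
\[
\int_{E_i}f^2\le\int_{E_i}F^2\le C\,\overline F(x_i)^2+C\int_{B(x_i,4)}h^2|\nabla F|^2.
\]
By \eqref{eq:super} and Proposition~\ref{prop:eigen}, $\int h^2|\nabla F|^2\le CL^{-2}$. Summing over $i$, we obtain
\[
\frac12\le CL\max_{\cC}\overline F^{\,2}+CL^{-2}.
\]
This proves \eqref{eq:large} once $L_0$ is large.

Finally, a segment between points $x,y\in\cC$ stays in $\cC$. If $d(x,y)\le2\theta L$ and $\theta L\ge4$, then Lemma~\ref{lem:chain} gives $|\overline F(x)-\overline F(y)|^2\le C\theta/L$. We obtain \eqref{eq:slow} by first fixing $\theta$ small and then requiring $L_0\ge4/\theta$.
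\end{proof}

\subsection{The Harnack Inequality and the Lower Bound}\label{sub:harnack}

The estimate \eqref{eq:CY} allows $u_1$ to change by a factor $e^{CL}$ over a distance $L$. The subsolution reduces this factor to a constant.

\begin{proposition}[Harnack inequality at scale $L$]\label{prop:harnack}
Let $\gamma:[0,\ell]\to\cC$ be a segment with $\ell>2\theta L$, and let $\gamma_*$ be its restriction to $[\theta L,\ell-\theta L]$. Then
\[
\sup_{N(\gamma_*)}u_1\le C\inf_{N(\gamma_*)}u_1.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:sub} with $\delta=AL^{-2}$. Choose $\eta$ equal to $1$ on $[\theta L-1,\ell-\theta L+1]$, with $|\eta'|\le2/(\theta L)$. Then $\chi=1$ on $N(\gamma_*)$. On $\{\varphi>0\}$, put $G=\log(u_1/\varphi)$, so that
\[
u_1\nabla(\chi\varphi/u_1)=\varphi\nabla\chi-\chi\varphi\nabla G.
\]
By \eqref{eq:ground} and $\lambda_1\ge\pi^2/4$, the squared $L^2$-norm of the left-hand side is at most $Q(\chi\varphi)$. Since $\ell\le6AL$, the estimate \eqref{eq:sub} gives
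\[
\frac14\int_{N(\gamma_*)}|\nabla G|^2\le\int_{\{\varphi>0\}}\chi^2\varphi^2|\nabla G|^2\le2Q(\chi\varphi)+2\int\varphi^2|\nabla\chi|^2\le\frac CL.
\]
By Lemma~\ref{lem:chain}, $\overline G$ varies by at most $C$ along $\gamma_*$. For each point $y$ of $\gamma_*$, the bounds \eqref{eq:CY} and $1/2\le\varphi\le1$ show that $|\log u_1-\overline G(y)|\le C$ on $B(y,1/4)$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
We may assume that $L\ge L_0$. The upper bound is contained in Proposition~\ref{prop:eigen}.

For the lower bound, let $F_1=u_1/h$. Choose $x_1\in\cC$ where $\overline F_1$ attains its maximum $M$ over $\cC$. By \eqref{eq:large}, $M\ge c_0L^{-1/2}$. Next choose $f\in\cS$ such that $F=f/h$ satisfies $\overline F(x_1)=0$. Changing the sign of $f$ if necessary, \eqref{eq:large} gives $x_2\in\cC$ with $\overline F(x_2)\ge c_0L^{-1/2}$.

Let $\gamma:[0,\ell]\to\cC$ be a segment from $x_1$ to $x_2$. By \eqref{eq:slow}, $\ell>2\theta L$. Let $\gamma_*$ be as in Proposition~\ref{prop:harnack}, with endpoints $y_1=\gamma(\theta L)$ and $y_2=\gamma(\ell-\theta L)$. Applying \eqref{eq:slow} to $F$ and to $F_1$, we get
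\[
|\overline F(y_1)|\le\frac{c_0}{4\sqrt L},\qquad \overline F_1(y_1)\ge\frac{3M}4,\qquad \overline F(y_2)\ge\frac{3c_0}{4\sqrt L},\qquad 0<\overline F_1(y_2)\le M.
\]
Consequently,
\begin{equation}\label{eq:ratio}
\frac{\overline F(y_2)}{\overline F_1(y_2)}-\frac{\overline F(y_1)}{\overline F_1(y_1)}\ge\Bigl(\frac34-\frac13\Bigr)\frac{c_0}{M\sqrt L}.
\end{equation}

Put $w=f/u_1=F/F_1$. The quotient $\overline F(y_i)/\overline F_1(y_i)$ is the mean of $w$ over $B(y_i,r_0)$ with respect to the weight $F_1$. By \eqref{eq:CY}, this weight varies by a bounded factor on the ball. So \eqref{eq:poincare} and Lemma~\ref{lem:area} give
\[
\left|\frac{\overline F(y_i)}{\overline F_1(y_i)}-\overline w(y_i)\right|^2\le C\int_{B(y_i,1/4)}|\nabla w|^2.
\]
Combining this with \eqref{eq:ratio} and Lemma~\ref{lem:chain}, we obtain
\[
\frac c{M^2L}\le CL\int_{N(\gamma_*)}|\nabla w|^2.
\]
Since $\overline F_1(y_1)\ge3M/4$ and $h\ge1/2$ on $N(\gamma_*)$, Proposition~\ref{prop:harnack} gives $u_1\ge cM$ on $N(\gamma_*)$. Therefore, by \eqref{eq:S},
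\[
\Gamma\ge\int u_1^2|\nabla w|^2\ge cM^2\int_{N(\gamma_*)}|\nabla w|^2\ge\frac c{L^2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:constant}
The flat cylinders $S^1\times[0,\varepsilon]$ have $D^2\Gamma\to\pi^2$ as $\varepsilon\to0$, so the best constant in Theorem~\ref{thm:main}(i) is at most $\pi^2$. We do not know whether it equals $\pi^2$.

The Euclidean constant $3\pi^2$ fails even for positively curved discs. On the disc $\{r\le1\}$ with metric $dr^2+\varepsilon^2\tanh^2(r/\varepsilon)\,d\vartheta^2$, the boundary is strictly convex, $R=1$, and $D\to1$. Thus $\lambda_1\ge\pi^2/4$. The test functions $\cos(\pi r/2)$ and $\cos(3\pi r/2)$ give $\lambda_2\le9\pi^2/4+o(1)$, so $D^2\Gamma\le2\pi^2+o(1)$.
\end{remark}

\section{Small Gaps in Dimensions $n\ge3$}\label{sec:higher}

All of our examples are graphs. If $\psi$ is a smooth function on $(M,g)$, its graph in $M\times\R$ has the induced metric $g_\psi=g+d\psi^2$. The Gauss equation gives
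\begin{equation}\label{eq:gauss}
\operatorname{Rm}_{g_\psi}(X,Y,Y,X)=\operatorname{Rm}_g(X,Y,Y,X)+\frac{\Hess_g\psi(X,X)\Hess_g\psi(Y,Y)-\Hess_g\psi(X,Y)^2}{1+|\nabla\psi|_g^2},
\end{equation}
and the height function satisfies
\begin{equation}\label{eq:height}
\Hess_{g_\psi}\psi=\frac{\Hess_g\psi}{1+|\nabla\psi|_g^2}.
\end{equation}
Thus, wherever $\sec_g\ge0$ and $\Hess_g\psi>0$, the metric $g_\psi$ has positive sectional curvature, and the regular sublevel sets of $\psi$ have strictly convex boundary.

\subsection{Convex Caps with Two Wells}

Write points of $\R^n$ as $(s,z)\in\R\times\R^{n-1}$. Given a function $\Phi(s,z)$, let $V(s)$ be the first Dirichlet eigenvalue of the slice
\[
\{z:\Phi(s,z)<0\},\qquad\text{with the metric }dz^2+(d_z\Phi)^2,
\]
whenever this slice is bounded and nonempty. If $\Phi$ is convex and even in $s$, the slice at $s=0$ is the largest. For $n\ge3$, it need not have the smallest eigenvalue.

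\begin{lemma}[A smaller cap with a smaller eigenvalue]\label{lem:slices}
Let $n\ge3$ and $0<\alpha\le1$. There is a smooth function $\Phi$ on $\R^n$, even in $s$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item The Hessian of $\Phi$ is positive definite, and $\{\Phi\le0\}$ is compact.
\item We have $|\nabla_z\Phi|\le2\alpha$, and $\partial_s\Phi$ is bounded.
\item The slices at $s=0$ and $s=1$ are nonempty, and $V(1)<V(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first perturb a single slice. Let $r=|z|$ and $\phi=\alpha(\sqrt{1+r^2}-\sqrt2)$. On the unit ball, the metric $dz^2+d\phi^2$ equals $q^2dr^2+r^2g_{S^{n-2}}$, where $q=\sqrt{1+\phi'^2}$. The Rayleigh quotient of a radial function $U$ is
\begin{equation}\label{eq:rayleigh}
\frac{\int_0^1q^{-1}U'^2\,r^{n-2}\,dr}{\int_0^1q\,U^2\,r^{n-2}\,dr}.
\end{equation}
Let $\mu$ be the first Dirichlet eigenvalue. Let $U$ be its eigenfunction, which is radial, normalized so that the denominator is $1$. Set
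\[
p=\frac{U'}q,\qquad P=p^2+\mu U^2,\qquad \sigma=\frac{\phi'}q=\frac{\alpha r}{\sqrt{1+(1+\alpha^2)r^2}},\qquad \Psi=\sigma Pr^{n-2}.
\]
The eigenvalue equation reads $p'=-(n-2)p/r-\mu qU$, and hence $P'=-2(n-2)p^2/r$. At $r=1$ we have $U=0$ and $P=p^2>0$. Therefore
\begin{equation}\label{eq:sign}
\frac{\Psi'(1)}{\Psi(1)}=\frac{\sigma'(1)}{\sigma(1)}-2(n-2)+(n-2)=\frac1{2+\alpha^2}-(n-2)<0.
\end{equation}
This is where we use $n\ge3$. Choose a nonzero $\zeta\in C_c^\infty((0,1))$ supported where $\Psi'<0$, and regard it as a radial function of $z$. If $\phi$ is replaced by $\phi+\delta\zeta^2$, then $\partial_\delta q=\sigma(\zeta^2)'$ at $\delta=0$. With $U$ held fixed, the derivative of \eqref{eq:rayleigh} at $\delta=0$ is thus
\[
-\int_0^1(\zeta^2)'\,\Psi\,dr=\int_0^1\zeta^2\,\Psi'\,dr<0.
\]
So for small $\delta>0$, the unit ball with the metric $dz^2+d(\phi+\delta\zeta^2)^2$ has first eigenvalue less than $\mu$. For small $\delta$, the set $\{\phi+\delta\zeta^2<0\}$ is still the open unit ball.

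We next join the two slices by a convex function. Let $b\in C_c^\infty(\R)$ be even, with $b(s)=s^2$ for $|s|\le2$. Let $\beta$ be smooth and even, with bounded derivative, with $\beta=0$ on $[-1,1]$, and with $\beta''>0$ elsewhere. Put
\[
\Phi_0(s,z)=\phi(z)+\delta\,b(s)\zeta(z)^2+\beta(s).
\]
On $\{|s|\le2,\ r\le1\}$, the Hessian of $\Phi_0$ in a direction $(\xi_0,\xi)\in\R\times\R^{n-1}$ equals
\[
\Hess\phi(\xi,\xi)+\delta s^2\bigl(\Hess(\zeta^2)(\xi,\xi)-8\,d\zeta(\xi)^2\bigr)+2\delta\bigl(\zeta\xi_0+2s\,d\zeta(\xi)\bigr)^2+\beta''\xi_0^2.
\]
For small $\delta$, this is at least $\frac12\Hess\phi(\xi,\xi)$. The part of the support of $b\zeta^2$ in $\{|s|\ge2\}$ is compact, and $\Hess(\phi+\beta)$ is positive definite there. So $\Hess\Phi_0$ is also positive definite there when $\delta$ is small. Outside the support of $b\zeta^2$, we have $\Phi_0=\phi+\beta$. Thus $\Hess\Phi_0$ is nonnegative everywhere, and it is positive in all directions with $\xi\ne0$.

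Fix such a $\delta$, small enough that also $|\nabla_z\Phi_0|\le2\alpha$, and set
\[
\Phi=\Phi_0+\nu\bigl(\sqrt{1+s^2}-1\bigr),\qquad \nu>0.
\]
Then (i) and (ii) hold, and $V(0)=\mu$. The slice at $s=1$ carries the metric $dz^2+d(\phi+\delta\zeta^2)^2$, and it exhausts the open unit ball as $\nu\to0$. Hence (iii) holds for small $\nu$.
\end{proof}

We now squeeze the graph of $\Phi$ toward the $s$-axis by a linear map, which preserves convexity. For $T\ge1$, define
\begin{equation}\label{eq:model}
\psi_T(s,y)=T^{-1}\Phi(s,Ty),\qquad \Omega_T=\{\psi_T\le0\}\subset\R^n,\qquad g_T=g_{\mathrm{Euc}}+d\psi_T^2.
\end{equation}
For large $T$ we have $|\nabla\psi_T|\le3\alpha$. The space $(\Omega_T,g_T)$ is the cap cut from the convex graph of $\psi_T$ by a hyperplane. It is diffeomorphic to a closed ball. By \eqref{eq:gauss} and \eqref{eq:height}, it has positive sectional curvature and strictly convex boundary.

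The widest part of $\Omega_T$ plays the role that a narrow neck plays in the negatively curved examples of~\cite{BCN,KN}. As in those papers, we show that $u_1$ is small there and then change its sign across that region. The decay estimate is Agmon's~\cite{Agm}.

\begin{proof}[Proof of Theorem~\ref{thm:exp}(ii)]
Fix $\alpha$ and $\Phi$ as in Lemma~\ref{lem:slices}. In this proof, constants may depend on $\Phi$ but not on $T$, and $T$ is large. Since $g_T$ is uniformly equivalent to the Euclidean metric, $D$ is comparable to $1$ and $R$ is comparable to $1/T$.

In the coordinates $(s,z)$ with $z=Ty$, the domain is the fixed set $\{\Phi\le0\}$, and $g_T=ds^2+T^{-2}(dz^2+d\Phi^2)$. This metric lies between $(1-C/T)\hat g_T$ and $(1+C/T)\hat g_T$, where
\[
\hat g_T=ds^2+T^{-2}\bigl(dz^2+(d_z\Phi)^2\bigr).
\]
Choose numbers $V(1)<v_1<v_2<V(0)$. The slices vary smoothly near $s=0$, so there is $s_0>0$ with $\min_{|s|\le2s_0}V(s)>v_2$. Applying the definition of $V$ on each slice gives
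\begin{equation}\label{eq:barrier}
\int|\nabla f|^2\ge v_2T^2\int f^2\qquad\text{for }f\in H^1_0(\Omega_T)\text{ supported in }\{|s|\le2s_0\}.
\end{equation}
On the other hand, take a smooth function $U(z)$, compactly supported in the slice at $s=1$, whose Rayleigh quotient there is less than $v_1$. Multiplying $U$ by a fixed function of $s$ supported sufficiently near $1$, we obtain a test function which shows that $\lambda_1\le v_1T^2$.

Let $k=\frac12T\sqrt{v_2-v_1}$ and $\omega(s)=\max\{e^{k(2s_0-|s|)}-1,0\}$. Since $|\nabla s|\le1$, we have $|\nabla\omega|^2\le k^2(\omega+1)^2\le2k^2\omega^2+2k^2$. Applying \eqref{eq:barrier} and \eqref{eq:ground} to $f=\omega u_1$, we get
\[
4k^2\int\omega^2u_1^2\le\int|\nabla\omega|^2u_1^2\le2k^2\int\omega^2u_1^2+2k^2.
\]
Thus $\int\omega^2u_1^2\le1$, and therefore
\begin{equation}\label{eq:decay}
m_T:=\int_{\{|s|\le s_0\}}u_1^2\le\bigl(e^{ks_0}-1\bigr)^{-2}\le e^{-cT}.
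\end{equation}

Let $\chi(s)$ be the odd function equal to $\min\{s/s_0,1\}$ for $s\ge0$. The reflection $s\mapsto-s$ is an isometry, so $u_1$ is even in $s$ and $\chi u_1$ is orthogonal to $u_1$. By \eqref{eq:ground},
\[
\Gamma\le\frac{\int|\nabla\chi|^2u_1^2}{\int\chi^2u_1^2}\le\frac{m_T}{s_0^2(1-m_T)}\le Ce^{-cT}.
\]

Finally, the extension of $u_1$ by zero is a weak subsolution of $\Delta_{g_T}u+\lambda_1u=0$ on $\R^n$, and $\lambda_1\le v_1T^2$. Apply the local boundedness estimate~\cite[Theorem~8.17]{GT} on balls of radius $1/T$. With \eqref{eq:decay}, it gives $u_1^2\le CT^ne^{-cT}$ on $\{s=0\}$. Also $\max u_1^2\ge|\Omega_T|^{-1}\ge1$, so by symmetry the maximum is attained on both sides of $\{s=0\}$. Since $D/R$ is comparable to $T$, the gap bound and the disconnectedness both follow. Taking $\alpha=1$ gives a constant $c_n$ that depends only on $n$.
\end{proof}

\subsection{Perturbations of a Positively Curved Metric}

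The slope $\alpha$ in the construction can be arbitrarily small. This allows us to insert the caps into a given manifold with an arbitrarily small loss in the lower curvature bound.

\begin{proof}[Proof of Theorem~\ref{thm:perturb}]
Use normal coordinates $x$ centered at $p$. Choose $r_1<\min\{\varepsilon,1/12\}$ so that these coordinates are defined near the closed ball $B=\{|x|\le r_1\}$ and $\Hess_g|x|^2\ge g$ on $B$. By compactness, $\sec_g\ge\kappa'$ on $B$ for some $\kappa'>\kappa$. Fix a smooth cutoff $\xi$, supported in the interior of $B$, with $\xi=1$ on $\{|x|\le r_1/2\}$. In this proof, $C$ and $C_1$ depend only on $g$, $p$, $r_1$ and $\xi$.

Let $0<\alpha\le1$. By the preceding proof, we can choose $T$ so that $\psi=\psi_T$ satisfies $|\nabla\psi|\le3\alpha$ and the cap \eqref{eq:model} has $D^2\Gamma<\varepsilon$. For small $t>0$, the function $\psi^t(x)=t\psi(x/t)$ satisfies
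\[
|\psi^t|\le3\alpha r_1+t|\psi(0)|\le\alpha/2\qquad\text{on }B.
\]
Let $G=\alpha(8|x|^2/r_1^2-1)$. Choose a smooth even convex function $\vartheta$ with $\vartheta(v)=|v|$ for $|v|\ge\alpha/4$, and form the regularized maximum
\[
H=\tfrac12\bigl(\psi^t+G+\vartheta(\psi^t-G)\bigr).
\]
This expression is convex and nondecreasing in the pair $(\psi^t,G)$, so $H$ is convex in the coordinates $x$. Moreover $|dH|\le C\alpha$ on $B$. We have $H=\psi^t$ for $|x|\le r_1/8$, and $H=G$ for $r_1/2\le|x|\le r_1$.

The Christoffel symbols are bounded on $B$, so $\Hess_gH\ge-C\alpha g$. For a sufficiently large $C_1$, set
\[
f=\xi\cdot\bigl(H+C_1\alpha|x|^2\bigr),\qquad \tilde g=g+df^2.
\]
Then $|\nabla f|\le C\alpha$ everywhere. On $\{|x|\le r_1/2\}$ we have $\Hess_gf>0$, and elsewhere $|\Hess_gf|\le C\alpha$. By \eqref{eq:gauss}, for small $\alpha$,
\[
g\le\tilde g\le(1+C\alpha^2)g,\qquad \sec_{\tilde g}\ge\frac{\kappa'-C\alpha^2}{1+C\alpha^2}\quad\text{on }B.
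\]
These bounds do not depend on $T$ or $t$. Fix $\alpha$ so small that $\tilde g\le(1+\varepsilon)g$ and $\sec_{\tilde g}>\kappa$, and then fix $T$ as above.

Let $\Omega^t=\{f\le0\}\cap\{|x|\le r_1/8\}$. On any compact subset of $\R^n$, for small $t$,
\[
t^{-1}f(tx)=\psi(x)+C_1\alpha t|x|^2.
\]
Hence the pullback of $(\Omega^t,t^{-2}\tilde g)$ under $x\mapsto tx$ converges smoothly to $(\Omega_T,g_T)$ as $t\to0$. The quantity $D^2\Gamma$ is scale invariant and is continuous under this convergence, so $D^2\Gamma<\varepsilon$ on $\Omega^t$ for small $t$.

By \eqref{eq:height}, $\Hess_{\tilde g}f>0$ on $\{|x|\le r_1/8\}$, so $\partial\Omega^t$ is strictly convex. Minimizing $\tilde g$-geodesics of $M$ between points of $\Omega^t$ have length $O(t)$, and so they stay in this ball. Since $f$ is convex along them, they stay in $\Omega^t$. Thus $\Omega^t$ is geodesically convex.
\end{proof}

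\begin{proof}[Proof of Theorem~\ref{thm:main}]
The definition \eqref{eq:L} gives $L\le D$, so part (i) follows from Theorem~\ref{thm:surface}. For part (ii), take the cap $(\Omega_T,g_T)$ of Theorem~\ref{thm:exp}(ii) with $T$ sufficiently large.
\end{proof}

\end{document}
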